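# Infinitely many sign-changing solutions of the Yamabe equation for generic metrics in dimension $n\ge 6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of dimension $n\ge6$, we show that the Yamabe equation has infinitely many sign-changing solutions for an open and dense set of metrics. No symmetry is assumed. The solutions are long chains of bubbles with alternating signs. They concentrate along a closed geodesic of the conformally invariant metric $|W_g|_g\,g$, where $W_g$ is the Weyl tensor.

## 1. Introduction

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n$. Put $c_n=\frac{n-2}{4(n-1)}$ and $2^*=\frac{2n}{n-2}$. We study sign-changing (nodal) solutions of the Yamabe equation
$$L_gu:=-\Delta_gu+c_nR_gu=|u|^{2^*-2}u. \tag{1.1}$$
The energy functional is even, so one expects infinitely many solutions, but the Palais–Smale condition fails.

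### Previous results

* **With symmetry.** The round sphere carries infinitely many nodal solutions (Ding [Di]; del Pino, Musso, Pacard and Pistoia [dPMPP]; Fernández and Petean [FP]). So do manifolds with suitable isometric group actions (Clapp and Fernández [CF]).
* **Without symmetry.** Suppose $g$ has positive Yamabe type and is not locally conformally flat. Ammann and Humbert [AH] obtained *one* nodal solution when $n\ge11$. Clapp, Pistoia and Tavares [CPT] extended this to $n=10$ under a pointwise curvature inequality.
* **Special metrics.** For $n\ge11$, Premoselli and Vétois [PVe] constructed particular perturbations of certain locally conformally flat metrics that have infinitely many nodal solutions.
* **Other potentials.** Vétois [V] proved multiplicity results with $c_nR_g$ replaced by other functions.

Both existence and multiplicity on general manifolds are described as largely open in [CPT] and [FP], respectively. To my knowledge, infinitely many nodal solutions were not known for any nonempty open set of metrics. For $6\le n\le9$, even one nodal solution was not known for generic metrics of positive Yamabe type.

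### New results

**Theorem 1.** *Let $M$ be a closed connected manifold of dimension $n\ge6$. For a $C^\infty$-open and dense set of metrics $g$, equation (1.1) has a sequence of sign-changing $C^2$ solutions with $\int_M|u|^{2^*}dv_g\to\infty$.*

On $\{W_g\ne0\}$ define the *Weyl metric* $\hat g=|W_g|_g\,g$. It depends only on the conformal class of $g$, and $|W_{\hat g}|_{\hat g}=1$. A closed geodesic is *nondegenerate* if it has no nonzero periodic normal Jacobi field. Let $S$ be the best constant in $S\|u\|_{2^*}^2\le\|\nabla u\|_2^2$ on $\mathbb R^n$.

**Theorem 2.** *Let $n\ge6$ and $\ker L_g=0$. Let $\gamma\subset\{W_g\neq0\}$ be an embedded nondegenerate closed geodesic of $\hat g$. Then for every large even $N$, (1.1) has a sign-changing solution $u_N$, made of $N$ bubbles with alternating signs, such that*
$$N^{-1}|u_N|^{2^*}dv_g\rightharpoonup S^{n/2}\mu_\gamma\qquad(N\to\infty).$$
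*Here $\mu_\gamma$ is $\hat g$-arclength on $\gamma$, normalized to have mass one.*

The condition $\ker L_g=0$ is automatic in positive Yamabe type. We make no claim for $n\le5$, or for exceptional metrics such as the locally conformally flat ones.

### The idea

Pistoia and Vaira [PVa] build clusters of finitely many positive bubbles for a linear perturbation of (1.1). Their key idea is to balance the Weyl term in the energy of each bubble against the interaction of nearby bubbles.

When the signs alternate, the interaction changes sign and no perturbation is needed. Heuristically, a chain of bubbles of scale $\mu$ and spacing $d$ has excess energy $-|W|^2\mu^4+(\mu/d)^{n-2}$ per bubble, up to constants. For $n\geq7$ the critical value in $\mu$ is a multiple of $(|W|^{1/2}d)^{4(n-2)/(n-6)}$. This is a discrete geodesic energy for $\hat g$.

The difficulty is that small errors in the $N$ individual forces could accumulate along the chain. We use a stress tensor to write each force, including its main error, as a difference of two fluxes. We then find a critical point from a bounded orbit of a pseudo-gradient flow.

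Using the number of bubbles as the parameter, with weighted sup norms, goes back to Wei and Yan [WY]. Chains of spikes for subcritical equations appear in [DP, dPWY, AMPW].

## 2. Preliminaries

Put $\nu=n-2$, $m=\nu/2$, $p=2^*-1$, $b=\nu|\mathbb S^{n-1}|$ and $f(u)=n\nu|u|^{p-1}u$. After multiplying $u$ by a constant, (1.1) becomes $L_gu=f(u)$. Its energy is
$$J_g(u)=\int\Big(\tfrac12uL_gu-\tfrac{n\nu}{p+1}|u|^{p+1}\Big)dv_g .$$
The problem is invariant under $(g,u)\mapsto(\Lambda^{4/\nu}g,u/\Lambda)$.

The bubbles $U_\delta(x)=\delta^m(\delta^2+|x|^2)^{-m}$ solve $-\Delta U_\delta=f(U_\delta)$. Write $U=U_1$. By [BE], the solutions in $D^{1,2}(\mathbb R^n)$ of $-\Delta\phi=f'(U)\phi$ are spanned by $Z_0=x\cdot\nabla U+mU$ and $Z_\alpha=\partial_\alpha U$, $1\le\alpha\le n$.

### 2.1 Conformal normal coordinates

Let $g_0$ be a metric. By [LP, §5], for each $\xi\in M$ there is a function $\Lambda_\xi>0$, with $\Lambda_\xi(\xi)=1$ and $d\Lambda_\xi(\xi)=0$, with the following property. In its normal coordinates $x$ at $\xi$, the metric $\Lambda_\xi^{4/\nu}g_0$ has determinant $1+O(|x|^{2n})$ and scalar curvature
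$$R=R_2+R_3+O(|x|^4),\qquad \Delta R_2=-\tfrac16|W_{g_0}(\xi)|^2,$$
where $R_k$ is a homogeneous polynomial of degree $k$.

The required finite jet of $\Lambda_\xi$ is found by a linear induction, so we may take $\Lambda_\xi$ smooth in $\xi$. Fix a radial cutoff $\chi$, equal to $1$ near $0$ and supported in the domain of all these charts.

**Lemma 3.** *If $|W_{g_0}|$ is constant near $\xi$, then $\Delta R_3=0$.*

*Proof.* Let $v_{\mu,\xi}=\Lambda_\xi\,\chi U_\mu(x)$ and $M_\mu=\int|x|^2(\chi U_\mu)^2dx$. Since $n\ge6$, both $\mu^\nu$ and $\int_{\operatorname{supp}\chi}|x|^3U_\mu^2$ are $o(M_\mu)$ as $\mu\to0$. The Gauss lemma gives
$$J_{g_0}(v_{\mu,\xi})-J_{\rm eucl}(\chi U_\mu)=\frac{c_n}2\int R(\chi U_\mu)^2+O(\mu^\nu)=\Big(\frac{c_n}{4n}\Delta R_2+o(1)\Big)M_\mu .$$

Now move $\xi$ with velocity $e$. Since $|x|^2=\operatorname{dist}_{g_0}(\xi,\cdot)^2+O(|x|^4)$ smoothly in $\xi$, we have
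$$\Lambda_\xi^{-1}\partial_\xi v_{\mu,\xi}[e]=-\partial_e(\chi U_\mu)+O(|x|U_\mu).$$
In the conformal metric, $L(\chi U_\mu)-f(\chi U_\mu)=c_nR\chi U_\mu+O(\mu^m|x|^n)$. Hence
$$\partial_\xi J_{g_0}(v_{\mu,\xi})[e]=\frac{c_n}2\int\partial_eR\,(\chi U_\mu)^2+o(M_\mu)=\Big(\frac{c_n}{4n}\partial_e\Delta R_3+o(1)\Big)M_\mu .$$
Both expansions are uniform in $\xi$, so the second limit is the $\xi$-derivative of the first. Thus $\partial_e\Delta R_3=-\frac16d|W_{g_0}|^2(e)$. ∎

### 2.2 The stress tensor

For a function $u$ and a vector field $X$, put
$$\mathcal D_Xu=Xu+\frac mn(\operatorname{div}X)u,\qquad T[u]=\big(du\otimes du-c_n\nabla^2(u^2)+c_nu^2\operatorname{Ric}\big)^\circ,$$
where $\circ$ denotes the trace-free part. For $u\in C^2$ and compactly supported $X$,
$$\int Lu\,\mathcal D_Xu=\int\langle T[u],\nabla X\rangle,\qquad \int f(u)\,\mathcal D_Xu=0. \tag{2.1}$$
This is a form of the Pohozaev–Schoen identity [Sc]. The second formula is the divergence theorem. For the first, integration by parts and the contracted Bianchi identity show that both sides equal
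$$\int\langle du\otimes du,\nabla X\rangle-\Big(\tfrac12|\nabla u|^2+\tfrac mnu\Delta u+\tfrac{c_n}nRu^2\Big)\operatorname{div}X-\tfrac{c_n}2u^2XR .$$

Where $u\ne0$, we have $T[u]=c_nu^2\operatorname{Ric}^\circ(|u|^{4/\nu}g)$. It follows that the densities $\langle T[u],\nabla X\rangle dv$ and $T[u](\nabla\psi,X)dv$ are conformally invariant. It also follows that $T[U_\delta]=0$ and $T[|x|^{-\nu}]=0$ in Euclidean space.

**Lemma 4.** *In $\mathbb R^n$, let $H=\sum_jq_j|x-z_j|^{-\nu}$ be a finite sum, and put $H_j=H-q_j|x-z_j|^{-\nu}$. Let $X$ be a constant field or a dilation field. Let $\psi\in C_c^\infty$ be constant near each $z_j$. Then*
$$\int T[H](\nabla\psi,X)=b\sum_j\psi(z_j)\,q_j\,(\mathcal D_XH_j)(z_j).$$

*Proof.* Mollify each pole radially on a small ball and apply the first identity of (2.1) to $\psi X$. Note that $\langle T,\nabla X\rangle=0$. The self-interaction of a pole vanishes, by the same identity applied to that pole alone. The remaining terms are evaluated by the mean value property, since $\mathcal D_XH_j$ is harmonic near $z_j$. ∎

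## 3. Chains of bubbles

Sections 3–6 prove Theorem 2. Choose a metric $g_0$ in the conformal class that is a constant multiple of $\hat g$ near $\gamma$ and gives $\gamma$ length $1$. Then $|W_{g_0}|^2$ equals a constant $\kappa>0$ near $\gamma$.

Take Fermi coordinates $(t,y)\in\mathbb R\times\mathbb R^{n-1}$ along $\gamma$, using a parallel frame. The points $(t,y)$ and $(t+1,Ay)$ coincide, where $A\in O(n-1)$ is the holonomy. The metric is Euclidean up to $O(|y|^2)$. Write the Jacobi equation as $y''+K(t)y=0$. With the index $1$ referring to $t$,
$$(\Gamma^1_{1k})_{1\le k\le n}=(0,-K(t)y)+O(|y|^2). \tag{3.1}$$

Let $N$ be large and even, and put $\varepsilon=1/N$. **Until Section 7 we work with $g=N^2g_0$**, rescale all coordinates accordingly, and write $L=L_g$.

### 3.1 Parameters

Let $E$ be the space of $\omega=(\lambda,s,a,y)$, where

* $\lambda\in\mathbb R$;
* $s$ and $a$ are $N$-periodic real sequences of mean zero;
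* $y:\mathbb Z\to\mathbb R^{n-1}$ satisfies $y_{i+N}=Ay_i$.

Put $(\partial y)_i=y_{i+1}-y_i$ and
$$\|y\|=\max(\varepsilon|y|_\infty,|\partial y|_\infty),\qquad\|\omega\|=\max(|\lambda|,|s|_\infty,|a|_\infty,\|y\|).$$
We consider $(t_0,\omega)\in\mathbb R\times E$ with $\|\omega\|\le\sigma_0$, where $\sigma_0$ is small and fixed. All constants in $\lesssim$, $\approx$ and $O(\cdot)$ are independent of $N$, of $(t_0,\omega)$ and of the index $i$. Terms $o(1)$ tend to zero as $N\to\infty$, uniformly in $(t_0,\omega)$ and $i$.

The centres $\xi_i\in M$ have Fermi coordinates
$$z_i=(t_i,y_i),\qquad t_{i+1}=t_i+1+a_i .$$

Fix a radial cutoff $0\le\beta\le1$, equal to $1$ on $B_{1/8}$ and supported in $B_{1/4}$. Put
$$I(\delta)=\int\beta|x|^2(\delta^2+|x|^2)^{-\nu}dx,\qquad D=\sum_{k\ge1}(-1)^{k-1}k^{-\nu}.$$
Then $I'<0$. As $\delta\to0$, $I(\delta)$ is asymptotic to a positive multiple of $\delta^{6-n}$ if $n\ge7$, and of $\log(1/\delta)$ if $n=6$. Define $\delta=\delta(\lambda)$ and the scales $\delta_i$ by
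$$\frac{c_n\kappa}{6n}\,\varepsilon^4I(\delta)=b\nu D(1+\lambda),\qquad\delta_i=\delta e^{s_i}. \tag{3.2}$$
Thus $\delta\to0$, and $\varepsilon^4\approx\delta^{n-6}$ if $n\ge7$. The quantities $(\log\delta_i,z_i)_{0\le i<N}$ form another smooth coordinate system on the parameter set.

Let $x$ denote the normal coordinates at $\xi_i$ of $g_i=\Lambda_{\xi_i}^{4/\nu}g$. Then $\Lambda_{\xi_i}-1$ and $g_i-g_{\rm eucl}$ are $O(\varepsilon^2|x|^2)$, and
$$\det g_i=1+O(|\varepsilon x|^{2n}),\qquad R_{g_i}=\varepsilon^4R_2+\varepsilon^5R_3+O(\varepsilon^6|x|^4). \tag{3.3}$$
These expansions may be differentiated. We have $\Delta R_2=-\kappa/6$, and $\Delta R_3=0$ by Lemma 3.

Put $r_i=\delta+\operatorname{dist}(\cdot,\xi_i)$ and $r=\min_ir_i$. The bubbles $B_i=\Lambda_{\xi_i}\chi(\varepsilon x)U_{\delta_i}(x)$ satisfy
$$|\nabla^kB_i|\lesssim\delta^mr_i^{-\nu-k},\qquad|LB_i-f(B_i)|\lesssim\varepsilon^4\delta^mr_i^{4-n}. \tag{3.4}$$

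Since $\gamma$ is embedded, $\operatorname{dist}(\xi_i,\xi_j)\approx|i-j|_N$, the distance in $\mathbb Z/N\mathbb Z$. Distinct centres are at distance at least $0.9$. If $\xi_i$ is the centre nearest to a given point, then $r_j\approx r+|i-j|_N$ there. As $r\lesssim N$, it follows that
$$\sum_{j\bmod N}r_j^{-q}\approx r^{-q}(1+r)\qquad(q>1). \tag{3.5}$$

### 3.2 The reduction

Put
$$\tau=n-\tfrac{13}4,\qquad w=r^{-1/2}(1+r)^{1/2-\tau},\qquad\eta=\delta^{1/2}+\varepsilon^{1/4},$$
and define $\|\phi\|_*=\sup|\phi|/w$ and $\|h\|_{**}=\sup r^2|h|/w$. We claim that
$$\|L^{-1}h\|_*\lesssim\|h\|_{**}. \tag{3.6}$$

By scaling, the Green function satisfies $|G|\lesssim\operatorname{dist}^{-\nu}$, and balls of radius $R$ have volume $O(R^n)$. Put $w_j=r_j^{-1/2}(1+r_j)^{-1/2-\tau}$. By (3.5), $w\approx\sum w_j$ and $r^{-2}w\approx\sum r_j^{-2}w_j$. The two decay exponents of $w_j$, namely $1/2$ and $\tau+1$, lie in $(0,\nu)$. Therefore
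$$\int|G(z,\cdot)|\,r_j^{-2}w_j\lesssim w_j(z).$$
To see this, split the integral into the ball of radius $r_j(z)/2$ about $z$, the rest of $\{r_j\le2r_j(z)\}$, and the complement. Summing over $j$ gives (3.6).

Fix a nonzero radial function $0\le\varrho\in C_c^\infty(\{|x|<1\})$, and put $k_\alpha=\varrho Z_\alpha$ for $0\le\alpha\le n$. The matrix $(\int k_\alpha Z_{\alpha'})$ is diagonal and positive definite. Define $\ell_{i\alpha}$ and $\Phi_{i\alpha}$ by
$$\ell_{i\alpha}(u)=\int k_\alpha(x)\,\delta_i^m\,(u/\Lambda_{\xi_i})(\delta_ix)\,dx=\int_M\Phi_{i\alpha}u\,dv_g .$$
Write $c\cdot\Phi=\sum c_{i\alpha}\Phi_{i\alpha}$. Then $\|c\cdot\Phi\|_{**}\approx\delta^{1/2-m}|c|_\infty$.

Our approximate solution is $\mathcal U=\sum_j(-1)^jB_j$, modified near each $\xi_i$ to be
$$\mathcal U=(-1)^iB_i+\big(1-\beta(x/16\delta)\big)\sum_{j\ne i}(-1)^jB_j .$$
Thus $\ell_{i\alpha}(\mathcal U)=(-1)^i\int k_\alpha U$.

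**Proposition 5.** *For large $N$ there are $u\in C^2(M)$ and $c$ such that*
$$Lu-f(u)=c\cdot\Phi,\qquad\ell_{i\alpha}(u)=(-1)^i\int k_\alpha U, \tag{3.7}$$
$$\|u-\mathcal U\|_*+\|c\cdot\Phi\|_{**}\lesssim\eta\,\delta^m. \tag{3.8}$$
*The map $(t_0,\omega)\mapsto u\in H^1(M)$ is $C^1$. For $k=0,1,2$,*
$$\begin{aligned}|\nabla^ku|&\lesssim\delta^mr^{-\tau-k}&&\text{where }r\ge\tfrac1{10},\\ |\nabla^k(u-(-1)^iB_i)|&\lesssim\delta^mr^{-1/2-k}&&\text{where }r_i\le\tfrac13.\end{aligned} \tag{3.9}$$
*The corresponding scale-invariant Hölder bounds hold for the second derivatives.*

*Proof.* **The error.** Near $\xi_i$ we have $\mathcal U=(-1)^iB_i+O(\delta^m)$. The cutoff contributes an error $O(\delta^{m-2})$ supported in $|x|\le4\delta$. Using (3.4), (3.5) and $(n-3)p\ge n$, we get
$$|L\mathcal U-f(\mathcal U)|\lesssim\delta^m\begin{cases}\delta^2r^{-4}+\varepsilon^4r^{4-n},&r\le1,\\ \delta^2r^{-n}+\varepsilon^4r^{5-n},&r\ge1.\end{cases}$$
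We have $\delta\le r\lesssim1/\varepsilon$, and $\varepsilon^4\approx\delta^{n-6}$ when $n\ge7$. Hence $\|L\mathcal U-f(\mathcal U)\|_{**}\lesssim\eta\delta^m$. Also, since $p-1\le1$,
$$r^2|f'(\mathcal U)|\lesssim\delta^2r^{-2}(1+r)\lesssim\delta/r. \tag{3.10}$$

**The linear problem.** We claim that solutions of
$$L\phi-f'(\mathcal U)\phi=h+c\cdot\Phi,\qquad\ell_{i\alpha}(\phi)=0,$$
satisfy $\|\phi\|_*+\|c\cdot\Phi\|_{**}\lesssim\|h\|_{**}$. Otherwise there is a sequence with $N\to\infty$, left side equal to $1$, and $\|h\|_{**}\to0$.

Take any sequence of indices $i$. A subsequence of $\delta_i^{1/2}\phi(\delta_ix)$ converges locally to a function $\hat\phi=O((1+|x|)^{-1/2})$ with
$$-\Delta\hat\phi-f'(U)\hat\phi=\sum\hat c_\alpha k_\alpha,\qquad\int k_\alpha\hat\phi=0,\qquad\hat c_\alpha=\lim\delta_i^{1/2-m}c_{i\alpha}.$$
Testing against $Z_\alpha$ gives $\hat c=0$, because the boundary terms at radius $R$ are $O(R^{-1/2})$. Iterating the Newtonian representation gives $\hat\phi=O(|x|^{-\nu})$ and $\hat\phi\in D^{1,2}$. So $\hat\phi$ is a combination of the $Z_\alpha$, and hence $\hat\phi=0$.

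The indices were arbitrary. Therefore $\|c\cdot\Phi\|_{**}\to0$, and $\sup_{r\le R\delta}|\phi|/w\to0$ for each $R$. By (3.10), $\|f'(\mathcal U)\phi\|_{**}\to0$. Then (3.6) gives $\|\phi\|_*\to0$, a contradiction. This proves the claim, and the Fredholm alternative gives solvability.

**The nonlinear problem.** We have $|f'(\mathcal U+\phi)-f'(\mathcal U)|\lesssim|\phi|^{p-1}$ and $r^2w^{p-1}\lesssim1$. So on $\{\|\phi\|_*\le\delta^m\}$ the map
$$\phi\mapsto f(\mathcal U+\phi)-f(\mathcal U)-f'(\mathcal U)\phi$$
has Lipschitz constant $O(\delta^2)$ from $\|\cdot\|_*$ to $\|\cdot\|_{**}$. The contraction principle gives a unique solution $u=\mathcal U+\phi$ of (3.7) in this ball, and it satisfies (3.8). The implicit function theorem gives $C^1$ dependence in $C^0(M)$, and then in $H^1$ by the equation.

**Derivatives.** Apply $W^{2,q}$ estimates and then Schauder estimates on balls whose radius is a small multiple of $r$. For $v=u-(-1)^iB_i$, write the difference of the nonlinear terms as $v\int_0^1f'((-1)^iB_i+\theta v)\,d\theta$. This coefficient is $O(r^{-2})$, in sup norm at the first step and in scaled Hölder norm at the second. The other terms are $O(\delta^mr^{-5/2})$ in scaled $C^1$ norm. Where $r\ge1/10$, argue in the same way with $Lu=f(u)$. This proves (3.9). ∎

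## 4. The forces on the bubbles

Put $\mathcal F(t_0,\omega)=-J_g(u)$ and $T=T[u]$. By (2.1),
$$\mathcal P(X):=\int(c\cdot\Phi)\,\mathcal D_Xu=\int\langle T,\nabla X\rangle .$$
In the coordinates $x$ at $\xi_i$, let $Y_i=x\cdot\nabla$ and $\beta_i=\beta(x)$. Let $X_{i,e}$ be the constant field with value $e\in T_{\xi_i}M$. In estimates we take $|e|\lesssim1$.

**Lemma 6.** *At a critical point of $\mathcal F$ we have $c=0$. In general,*
$$\frac{\partial\mathcal F}{\partial\log\delta_i}=\mathcal P(\beta_iY_i)+O(\varepsilon^2\delta^\nu),\qquad\partial_{\xi_i}\mathcal F[e]=\mathcal P(\beta_iX_{i,e})+O(\varepsilon^2\delta^\nu).$$

*Proof.* Differentiating the constraints in (3.7) gives
$$\dot{\mathcal F}=-\sum c_{j\alpha}\ell_{j\alpha}(\dot u)=\sum c_{j\alpha}\dot\ell_{j\alpha}(u).$$
The functional $\ell_{j\alpha}$ depends only on $\delta_j$, $\xi_j$ and the frame at $\xi_j$. Rotating the frame does not change $u$, so we may move it by parallel transport.

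When $\xi_i$ moves with velocity $e$, the point with coordinates $x$ moves with velocity $e+O(\varepsilon^2|x|^2)$. Indeed, before rescaling this point is $\exp^{g_0}_{\xi_i}(x+O(|x|^3))$, and a Jacobi field with initial data $(e,0)$ equals $e+O(|x|^2)$.

On $|x|\le\delta_i$ we have $|u|+\delta|\nabla u|\lesssim\delta^{-m}$. Hence
$$(\partial_{\log\delta_i}\ell_{i\alpha})(u)=\ell_{i\alpha}(\mathcal D_{Y_i}u)+O(\varepsilon^2\delta),\qquad(\partial_{\xi_i}\ell_{i\alpha}[e])(u)=\ell_{i\alpha}(\mathcal D_{X_{i,e}}u)+O(\varepsilon^2\delta).$$
Since $|c|_\infty\lesssim\delta^{\nu-1/2}$ by (3.8), the two formulas follow.

Multiply the translation derivatives by $\delta_i$. By (3.9), the matrix of all these derivatives is then $(-1)^i\int k_\alpha Z_{\alpha'}+o(1)$, which is invertible. So $d\mathcal F=0$ forces $c=0$. ∎

**Lemma 7 (self-forces).**
$$\int\beta_i\langle T,\nabla X_{i,e}\rangle=O(\varepsilon^2\delta^\nu),\qquad\int\beta_i\langle T,\nabla Y_i\rangle=b\nu\delta^\nu\big(D(1+\lambda)e^{4s_i}+o(1)\big).$$

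*Proof.* By conformal invariance we may compute in $g_i$. Let $X$ be either field. The trace-free symmetric part of $\nabla X$ is $O(\varepsilon^2|x|)$ on $\operatorname{supp}\beta$. By (3.9),
$$|T[u/\Lambda_{\xi_i}]-T[U_{\delta_i}]|\lesssim\delta^\nu r^{-n-1/2}.$$
So replacing $T$ by $T[U_{\delta_i}]$ costs $O(\varepsilon^2\delta^\nu)$.

On $\operatorname{supp}\nabla\beta$ we have $T[U_{\delta_i}]=O(\varepsilon^2\delta^\nu)$, because its Euclidean counterpart vanishes. Apply (2.1) to $U_{\delta_i}$ and $\beta X$, and use (3.3). Up to $O(\varepsilon^2\delta^\nu)$, the integral equals $c_n\int R_{g_i}U_{\delta_i}\mathcal D_{\beta X}U_{\delta_i}\,dx$. Integrating by parts, with the same error, gives respectively
$$-\frac{c_n}2\int\beta\,\partial_eR_{g_i}\,U_{\delta_i}^2\qquad\text{and}\qquad-c_n\int\beta\big(R_{g_i}+\tfrac12x\cdot\nabla R_{g_i}\big)U_{\delta_i}^2 .$$

In the first integral, $\partial_eR_2$ is odd and $\partial_eR_3$ is a harmonic quadratic form. Both have zero spherical means. The remainder is $O(\varepsilon^6\delta^\nu I(\delta))=O(\varepsilon^2\delta^\nu)$.

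The spherical mean of $R_2$ is $-\kappa|x|^2/(12n)$. So the second integral is
$$(1+o(1))\,\frac{c_n\kappa}{6n}\,\varepsilon^4\delta_i^\nu I(\delta_i).$$
Finally use (3.2) and $\delta_i^\nu I(\delta_i)=(e^{4s_i}+o(1))\,\delta^\nu I(\delta)$. ∎

Define the normalized forces
$$S_i=\frac1{b\nu\delta^\nu}\frac{\partial\mathcal F}{\partial\log\delta_i},\qquad F_i=\frac1{b\nu\delta^\nu}\frac{\partial\mathcal F}{\partial z_i}.$$

Choose a smooth function $\zeta$ with $\zeta=0$ on $(-\infty,\frac13]$ and $\zeta=1$ on $[\frac23,\infty)$, and put $\zeta_i=\zeta(t-t_i)$. Let $\chi_1=\chi_1(\varepsilon y)$ be a cutoff to a thin $g_0$-tube about $\gamma$, equal to $1$ for $|\varepsilon y|\le2\sigma_0$. For $\sigma_0$ small, the slab
$$\Sigma_i=\{|t-t_i|\le1\}\cap\operatorname{supp}\chi_1$$
lies in the charts at both $\xi_i$ and $\xi_{i-1}$. Define the *flux* $\Theta_i\in T^*_{\xi_i}M$ by
$$\Theta_i(e)=\frac1{b\nu\delta^\nu}\int_{\Sigma_i}\chi_1\,T(\nabla\zeta_i,X_{i,e}).$$

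We identify covectors with their Fermi components. We write $O^*$ for any quantity bounded by $C\|\omega\|^2+o(1)$. Put $q_j=(-1)^je^{ms_j}$ and $K_i=K(\varepsilon(t_0+i))$.

**Proposition 8.** *With sums over $\mathbb Z$ and Euclidean norms,*
$$S_i=D(1+\lambda)e^{4s_i}+\frac12\sum_{j\ne i}\frac{q_iq_j}{|z_i-z_j|^\nu}+O^*, \tag{4.1}$$
$$\Theta_i=-\sum_{j\le i<l}q_jq_l\frac{z_l-z_j}{|z_l-z_j|^n}+O^*, \tag{4.2}$$
$$F_i=\Theta_{i-1}-\Theta_i-\varepsilon^2D\,(0,K_iy_i)+\varepsilon\,O^*. \tag{4.3}$$

The factor $\varepsilon$ in the error of (4.3) is what prevents errors from accumulating.

*Proof.* By (3.9), $|T|\lesssim\delta^\nu r^{-2\tau-2}$ where $r\ge1/10$. On that part of $\Sigma_i$ we have $r\approx r_i\approx r_{i-1}$. The set $\Sigma_i\cap\{r\le R\}$ has volume $O(R^{n-1})$. Since $2\tau>n-1$,
$$\int_{\Sigma_i\cap\{r\ge1/10\}}r^2|T|\lesssim\delta^\nu. \tag{4.4}$$

**Proof of (4.1) and (4.2).** Take any sequence of parameters and indices $i$ with $N\to\infty$. Centre the Fermi coordinates at $z_i$, relabel, and pass to a subsequence. We may assume that all $q_j$ and $z_j$ converge, and that the metric converges locally to a constant metric.

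By (3.8) and (3.9),
$$\delta^{-m}u\to H=\sum_{j\in\mathbb Z}q_j|x-z_j|^{-\nu}$$
in $C^2_{\rm loc}$ away from the poles. Here norms are taken in the limit metric. By (4.4), the integral defining $\Theta_i$ converges to the corresponding integral for $H$.

Apply Lemma 4 to finite partial sums of $H$, in two ways.

* Take $\psi=\beta_i$ and $X=Y_i$. This gives $\int T[H](\nabla\beta_i,Y_i)=bm\,q_iH_i(z_i)$.
* Take $X=e$ and $\psi=1-\zeta_i$, cut off at a radius tending to infinity. The interactions between poles with indices $\le i$ cancel in pairs. This gives
$$-\int T[H](\nabla\zeta_i,e)=b\nu\sum_{j\le i<l}q_jq_l\frac{\langle z_l-z_j,e\rangle}{|z_l-z_j|^n}.$$

Both identities pass to the infinite sum by dominated convergence, since the tensors are $O((1+|x|)^{4-2n})$ on the supports of the gradients. Together with Lemmas 6 and 7, they prove (4.1) and (4.2) with error $o(1)$, when norms and duals are taken in $g(\xi_i)$. Replacing $g(\xi_i)$ by the Euclidean metric costs $O(|\varepsilon y_i|^2)=O(\|\omega\|^2)$.

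**Proof of (4.3).** Let $\psi_i=(\zeta_{i-1}-\zeta_i)\chi_1$. It equals $1$ on $\operatorname{supp}\beta_i$ and vanishes within distance $1/5$ of the other centres. Hence $\mathcal P(\beta_iX_{i,e})=\mathcal P(\psi_iX_{i,e})$.

Expand $\nabla(\psi_iX_{i,e})$. On $\Sigma_i\cap\{r\ge1/10\}$ we have $|\nabla X_{i,e}|\lesssim\varepsilon^2r$ and $|\nabla\chi_1|\lesssim\varepsilon^2r^2$. So (4.4) and Lemma 7 give
$$\mathcal P(\psi_iX_{i,e})=\int\chi_1T(\nabla\zeta_{i-1}-\nabla\zeta_i,X_{i,e})+O(\varepsilon^2\delta^\nu).$$

Let $e'$ be the parallel transport of $e$ to $\xi_{i-1}$ along the coordinate segment. Integrating the bound on $\nabla X$ gives $|X_{i,e}-X_{i-1,e'}|\lesssim\varepsilon^2r^2$ on $\operatorname{supp}(\chi_1\nabla\zeta_{i-1})$. By (4.4) and Lemma 6,
$$F_i(e)=\Theta_{i-1}(e')-\Theta_i(e)+O(\varepsilon^2).$$
In components, with $\Gamma$ the Christoffel symbols of $g_0$, this reads
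$$(F_i)_k=(\Theta_{i-1}-\Theta_i)_k+\varepsilon\,\Gamma^l_{jk}(\varepsilon z_i)\,(z_i-z_{i-1})^j\,(\Theta_{i-1})_l+O(\varepsilon^2).$$

Now $\Gamma(\varepsilon z_i)=O(\|\omega\|)$ and $z_i-z_{i-1}=e_1+O(\|\omega\|)$. By (4.2), $\Theta_{i-1}=De_1+O(\|\omega\|)+o(1)$. Also $\varepsilon t_i=\varepsilon(t_0+i)+O(\|\omega\|)$. So (3.1) gives (4.3). ∎

## 5. The linearized chain

Define convolution operators $\mathcal M=(\mathcal M^1,\mathcal M^2)$ and $\mathcal C$ on bounded sequences by
$$\mathcal M^1(s,a)_i=4Ds_i-\frac12\sum_{k\ge1}\frac{(-1)^{k-1}}{k^\nu}\Big[m(2s_i+s_{i+k}+s_{i-k})-\frac\nu k\sum_{l=i-k}^{i+k-1}a_l\Big],$$
$$\mathcal M^2(s,a)_i=\sum_{k\ge1}\frac{(-1)^{k-1}}{k^{\nu+1}}\sum_{j=i-k+1}^i\Big[m(s_j+s_{j+k})-\frac{\nu+1}k\sum_{l=j}^{j+k-1}a_l\Big],$$
$$(\mathcal Cv)_i=\sum_{k\ge1}\frac{(-1)^{k-1}}{k^{\nu+2}}\sum_{j=i-k+1}^i\ \sum_{l=j}^{j+k-1}v_l .$$
Their kernels lie in $\ell^1$ and do not depend on $N$.

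Since $z_l-z_j=(l-j)(e_1+O(\|\omega\|))$, Taylor expansion of (4.1) and (4.2) gives
$$S_i=D\lambda+\mathcal M^1(s,a)_i+O^*,\qquad\Theta_i=\big(D+\mathcal M^2(s,a)_i,\ (\mathcal C\partial y)_i\big)+O^*. \tag{5.1}$$

**Lemma 9 (no resonance).** *For every purely imaginary $\mu$, including $0$, the operators $\mathcal M-\mu$ and $\mathcal C-\mu$ are invertible. Their inverses are convolutions with $\ell^1$ kernels that depend continuously on $\mu$.*

*Proof.* Test on $s_j=\hat se^{2j\vartheta\sqrt{-1}}$ and $a_j=\hat ae^{(2j+1)\vartheta\sqrt{-1}}$. Put
$$P_h(\vartheta)=\sum_{k\ge1}\frac{(-1)^{k-1}}{k^\nu}(\cos k\vartheta)^{2-h}\Big(\frac{\sin k\vartheta}{k\sin\vartheta}\Big)^h,\qquad h=0,1,2.$$
The symbol of $\mathcal C$ is $P_2$. The symbol of $\mathcal M$ is
$$\begin{pmatrix}4D-\nu P_0&\nu P_1\\ \nu P_1&-(\nu+1)P_2\end{pmatrix}.$$

Let $\rho=\sum_{k\ge2}k^{-\nu}$. Since $\nu\ge4$, we have $\rho\le2^{4-\nu}/12$, so $\rho\le1/12$ and $\nu^2\rho\le4/3$. Each of
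$$|D-1|,\quad|P_0-\cos^2\vartheta|,\quad|P_1-\cos\vartheta|,\quad|P_2-1|$$
is at most $\rho$. Hence $P_2>0$ and $P_0P_2-P_1^2\le5\rho$. Minus the determinant of the matrix equals
$$4(\nu+1)DP_2-\nu P_0P_2-\nu^2(P_0P_2-P_1^2)\ \ge\ 3(\nu+1)-\tfrac65\nu-7\ >\ 0 .$$
Both symbols are real symmetric and invertible, so they have no purely imaginary eigenvalue. Wiener's lemma completes the proof. ∎

We now define a pseudo-gradient $\mathcal V(t_0,\omega)\in E$. Its $\lambda$-component is $-N^{-1}\sum_iS_i$. Its $(s,a,y)$-component is $(b\nu\delta^\nu)^{-1}$ times the gradient of $\mathcal F$ for the Hilbert norm
$$\Big(\sum_{i\bmod N}s_i^2+a_i^2+|(\partial y)_i|^2+\varepsilon^2|y_i|^2\Big)^{1/2}.$$
Since $\delta'(\lambda)<0$, the $\lambda$-component is a positive multiple of $\partial_\lambda\mathcal F$. So for some $c(N)>0$,
$$d_\omega\mathcal F[\mathcal V]\ge c(N)\,|d_\omega\mathcal F|^2. \tag{5.2}$$

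Let $(\partial^*v)_i=v_{i-1}-v_i$ and $\mathcal H=\partial^*\partial+\varepsilon^2$. With $(Ky)_i=K_iy_i$, define
$$\mathcal J(t_0)\omega=\Big(-D\lambda,\ \ \mathcal M(s,a),\ \ \mathcal H^{-1}(\partial^*\mathcal C\partial-\varepsilon^2DK)y\Big).$$

**Proposition 10.** *We have $\|\mathcal V-\mathcal J(t_0)\omega\|\le C\|\omega\|^2+o(1)$. There is a constant $C_0$ such that, for all large $N$, all $t_0$ and all purely imaginary $\mu$,*
$$\|\mathcal J(t_0)\|\le C_0,\qquad\|(\mathcal J(t_0)-\mu)^{-1}\|\le C_0 .$$

*Proof.* The kernel of $\mathcal H^{-1}$ on $\mathbb Z$ is $h_k=\rho^{|k|}/(\rho^{-1}-\rho)$, where now $0<\rho<1$ solves $\rho+\rho^{-1}=2+\varepsilon^2$. It satisfies
$$|h|_{\ell^1}=\varepsilon^{-2},\qquad|\partial h|_{\ell^1}\lesssim\varepsilon^{-1},\qquad|\partial^*\partial h|_{\ell^1}\le2 .$$
Hence
$$\|\mathcal H^{-1}(\partial^*v+\varepsilon v')\|\lesssim|v|_\infty+|v'|_\infty. \tag{5.3}$$
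This bounds $\mathcal J$.

**The expansion.** Fix $t_0$ and sum (4.3) by parts over a period:
$$\sum F_i\cdot dz_i=\sum\Theta_i\cdot\big(da_i,\,d(\partial y)_i\big)-\varepsilon^2D\sum K_iy_i\cdot dy_i+\varepsilon\sum O^*\cdot dz_i .$$
For $0\le i<N$ we have $dt_i=\sum_{0\le j<i}da_j$, so $\varepsilon\sum O^*dt_i=\sum O^*da_j$. Now insert (5.1). Use that $\sum da_i=0$ and that $\mathcal M$ preserves periodic sequences of mean zero. With (5.3), this gives the estimate for $\mathcal V$.

**The resolvent.** By the Neumann series it suffices to treat bounded $\mu$. By Lemma 9 it suffices to treat the $y$-block $\mathcal J_\perp$. Conjugating by a power of $A$, we may assume $0\le t_0\le N$.

Suppose the bound fails. Then along a sequence $N\to\infty$ there are $y$ with $\|y\|=1$ such that $v=(\mathcal J_\perp-\mu)y$ satisfies $\|v\|\to0$. We may assume that $\mu$ converges and that $\varepsilon t_0\to t_*$. Put $\pi=(\mathcal C-\mu)\partial y-\partial v$. Then
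$$\pi_i-\pi_{i-1}=-\varepsilon\big((DK_i+\mu)\varepsilon y_i+\varepsilon v_i\big).$$

As functions of $\varepsilon i$, both $\varepsilon y_i$ and $\pi_i$ are uniformly bounded and uniformly Lipschitz. Along a subsequence they converge uniformly to functions $Y$ and $\Pi$ with
$$Y(t+1)=AY(t),\qquad\Pi'=-(DK(t_*+\cdot)+\mu)Y .$$
The kernel of $(\mathcal C-\mu)^{-1}$ lies in $\ell^1$ and has sum $(D-\mu)^{-1}$. Also $|\pi_{i+k}-\pi_i|\lesssim\min(1,\varepsilon|k|)$. Therefore $|\partial y-\pi/(D-\mu)|_\infty\to0$.

Thus $Y'=\Pi/(D-\mu)$, and $Y\ne0$ because $\|y\|=1$. Moreover
$$(D-\mu)Y''+(DK(t_*+\cdot)+\mu)Y=0 .$$
Pair this with $\bar Y$ and integrate over a period. The imaginary part gives $\mu\int(|Y'|^2+|Y|^2)=0$, so $\mu=0$. Then $Y$ is a nonzero periodic normal Jacobi field. This contradicts the nondegeneracy of $\gamma$. ∎

## 6. Proof of Theorem 2

The variable $t_0$ slides the chain along $\gamma$, and we have no nondegeneracy in that direction. The next lemma requires none. Its linear step is the usual argument for slowly varying exponential dichotomies [Co].

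**Lemma 11.** *For each $C_0$ there is $c_0>0$ with the following property. Let $E$ be a finite-dimensional normed space and $\bar B_\sigma$ its closed ball of radius $\sigma$. Assume:*

1. *$\mathcal J:\mathbb R\to\operatorname{End}E$ is Lipschitz and satisfies the two operator bounds of Proposition 10;*
2. *$\mathcal V:\mathbb R\times\bar B_\sigma\to E$ is continuous, and $\|\mathcal V(t,\omega)-\mathcal J(t)\omega\|\le c_0\sigma$;*
3. *$\mathcal F\in C^1(\mathbb R\times\bar B_\sigma)$, both $\mathcal F$ and $\partial_t\mathcal F$ are bounded, and $d_\omega\mathcal F[\mathcal V]\ge0$.*

*Then $\inf\big((\partial_t\mathcal F)^2+d_\omega\mathcal F[\mathcal V]\big)=0$.*

*Proof.* The resolvent of $\mathcal J(t)$ is bounded by $2C_0$ on $|\operatorname{Re}\mu|\le1/(2C_0)$, and by $1$ on $|\mu|\ge C_0+1$. Take contour integrals around the stable and unstable spectra. They show that, for fixed $t$, the operator $\frac d{d\theta}-\mathcal J(t)$ has a Green kernel with
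$$\|G_t(\theta)\|\le C_1e^{-|\theta|/(2C_0)},\qquad C_1=C_1(C_0).$$

Let $t(\theta)$ have Lipschitz constant at most $\iota$. The kernels $G_{t(\theta')}(\theta-\theta')$ and $G_{t(\theta)}(\theta-\theta')$ give right and left inverses of $\frac d{d\theta}-\mathcal J(t(\theta))$, up to operators of norm $O(\iota\operatorname{Lip}\mathcal J)$ on bounded functions. Fix $\iota>0$ small. Then for bounded continuous $h$, the equation
$$\omega'=\mathcal J(t(\theta))\omega+h$$
has a unique bounded solution on $\mathbb R$. It satisfies $\sup\|\omega\|\le C_2\sup\|h\|$, with $C_2=C_2(C_0)$.

Put $c_0=1/C_2$, and choose $\iota'>0$ with $\iota'|\partial_t\mathcal F|\le\iota$. Let $\mathcal K$ be the set of curves $(t,\omega):\mathbb R\to\mathbb R\times\bar B_\sigma$ with
$$t(0)=0,\qquad\operatorname{Lip}t\le\iota,\qquad\operatorname{Lip}\omega\le(C_0+c_0)\sigma .$$
It is convex, and compact for locally uniform convergence.

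Map $(t,\omega)\in\mathcal K$ to $(\tilde t,\tilde\omega)$, where $\tilde t(0)=0$, $\tilde\omega$ is bounded, and
$$\tilde t'=\iota'\partial_t\mathcal F(t,\omega),\qquad\tilde\omega'=\mathcal J(t)\tilde\omega+\mathcal V(t,\omega)-\mathcal J(t)\omega .$$
This maps $\mathcal K$ into itself. It is continuous, by compactness and the uniqueness of bounded solutions. The Schauder–Tychonoff theorem gives a fixed point. Along it,
$$\frac{d\mathcal F}{d\theta}=\iota'(\partial_t\mathcal F)^2+d_\omega\mathcal F[\mathcal V]\ge0 .$$
Since $\mathcal F$ is bounded, the right side has infimum zero. ∎

Choose $\sigma=\sigma_N\to0$ so slowly that the $o(1)$ in Proposition 10 is $o(\sigma_N)$. The parameters $(t_0,\lambda,s,a,y)$ and $(t_0+N,\lambda,s,a,Ay)$ give the same function $u$. Modulo this identification, $\mathbb R\times\bar B_\sigma$ is compact.

Lemma 11 therefore applies for large $N$. By (5.2) and compactness, $\mathcal F$ has a critical point with $\|\omega\|\le\sigma_N$. By Lemma 6, the corresponding $u$ solves $Lu=f(u)$. It changes sign, because $u(\xi_i)=(-1)^i\delta_i^{-m}(1+o(1))$.

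By (3.9),
$$\int_{r_i\le1/5}|u|^{2^*}=\int_{\mathbb R^n}U^{2^*}+o(1)\quad\text{for every }i,\qquad\int_{r\ge1/5}|u|^{2^*}\lesssim N\delta^n,$$
where the second bound uses $2^*\tau>n$. Since $\sigma_N\to0$, the centres equidistribute along $\gamma$ in $(M,g_0)$. Finally, multiply $u$ by $(n\nu)^{\nu/4}$ and return to the original metric by conformal invariance. This proves Theorem 2. ∎

## 7. Proof of Theorem 1

Let $\mathcal G$ be the set of metrics $g$ such that $\ker L_g=0$, $W_g$ vanishes nowhere, and $\hat g$ has an embedded nondegenerate closed geodesic. This set is conformally invariant. It is open, because nondegenerate closed geodesics persist by the implicit function theorem. By Theorem 2, it remains to prove that $\mathcal G$ is dense.

The metrics with $\ker L_g=0$ form an open dense set [GHJL]. The condition $W=0$ defines a submanifold of the 2-jets of metrics, of codimension
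$$\frac{n(n+1)(n+2)(n-3)}{12}>n .$$
By Thom's jet transversality theorem, the metrics with nowhere vanishing $W$ also form an open dense set.

Start from a metric with both properties. By conformal invariance we may assume $g=\hat g$, so that $|W|=1$. Every closed Riemannian manifold has a nonconstant closed geodesic (Lyusternik and Fet [LF]). Let $\gamma$ be a prime one. By uniqueness for the geodesic equation, two branches at a self-intersection have linearly independent tangents. So there are only finitely many self-intersections.

The Weyl metric cannot be perturbed arbitrarily, but the following lemma gives enough freedom.

**Lemma 12.** *Let $k\in\{1,2\}$. Let $Q(t,y)$ be a smooth family of homogeneous polynomials of degree $k$ on the normal spaces of $\gamma$, vanishing for $t$ near the self-intersections. Then there is a symmetric tensor $h$, vanishing near the self-intersections, such that for small $s$*
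$$\widehat{g+sh}=(1+sQ)g+O(s|y|^{k+1})\qquad\text{near }\gamma .$$

*Proof.* Take $h$ homogeneous of degree $k+2$ in $y$, cut off in a thin tube around the arcs that support $Q$. Modulo $O(s|y|^{k+1})$, the curvature changes only through the second normal derivatives of $h$. Thus
$$|W_{g+sh}|=1+s\,\mathcal A_th+O(s|y|^{k+1}),\qquad\mathcal A_th=C\sum W^{i\alpha j\alpha'}(\gamma(t))\,\partial_{y_\alpha}\partial_{y_{\alpha'}}h_{ij},$$
where $C\ne0$ is a universal constant.

We claim that $\mathcal A_t$ maps onto the homogeneous polynomials of degree $k$. Since $W\ne0$, its sectional curvature is nonzero on some 2-plane. Every 2-plane meets $\gamma'(t)^\perp$ nontrivially. So for some vector $v$, the quadratic form $y\mapsto W(v,y,v,y)$ on $\gamma'(t)^\perp$ is nonzero.

On tensors $h=\varphi(y)\,v^\flat\otimes v^\flat$, the map $\mathcal A_t$ is therefore a nonzero homogeneous second-order operator with constant coefficients. Such an operator maps polynomials of degree $k+2$ onto those of degree $k$. Indeed, its adjoint for the inner product $\varphi_1(\partial)\varphi_2$ is multiplication by a nonzero polynomial, which is injective.

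So $\mathcal A_t$ has a right inverse depending smoothly on $t$. Apply it to $Q$. ∎

**Making $\gamma$ nondegenerate.** Take $Q=-\varphi(t)|y|^2$, where $\varphi\ge0$ is nonzero and vanishes near the self-intersections. Then $\gamma$ remains a geodesic of the new Weyl metric. Its Jacobi operator is $y''+(K+s\varphi)y$.

The form $\int\varphi|y|^2$ is positive definite on the old kernel, because a nonzero Jacobi field cannot vanish on an interval. By first-order perturbation theory, the kernel is trivial for small $s\ne0$. Fix such an $s$, and again normalize so that $g=\hat g$.

**Making $\gamma$ embedded.** Choose a periodic normal field $V$ that solves the Jacobi equation near the self-intersection parameters and satisfies
$$V(t_1)-V(t_2)\notin\operatorname{span}\{\gamma'(t_1),\gamma'(t_2)\}\quad\text{whenever }\gamma(t_1)=\gamma(t_2),\ t_1\ne t_2. \tag{7.1}$$
This is possible. The finitely many values $V(t_j)$ can be prescribed freely, and each condition excludes a proper linear subspace because $n\ge3$.

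Apply Lemma 12 with $Q=2\langle V''+KV,y\rangle$. By the implicit function theorem, the new Weyl metric has a nondegenerate closed geodesic $\gamma_s$ near $\gamma$, written as a normal graph. Its first variation $\dot V$ solves $\dot V''+K\dot V=\frac12\nabla_yQ$. By nondegeneracy $\dot V=V$, so
$$\gamma_s=\exp_\gamma\big(sV+O(s^2)\big).$$

Suppose that $\gamma_s(t_1^s)=\gamma_s(t_2^s)$ with $t_1^s\ne t_2^s$, along a sequence of nonzero $s\to0$. The curves $\gamma_s$ are uniformly locally injective. So a subsequence of $(t_1^s,t_2^s)$ converges to a self-intersection pair $(t_1,t_2)$ of $\gamma$. The two tangents there are independent, so $t_j^s-t_j=O(s)$. Dividing the equation $\gamma_s(t_1^s)-\gamma_s(t_2^s)=0$ by $s$ in a chart and letting $s\to0$ contradicts (7.1).

Thus $\gamma_s$ is embedded for small $s\ne0$, and $g+sh\in\mathcal G$. This proves Theorem 1. ∎
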